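\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\h}{\hbar}
\newcommand{\vt}{\vartheta}
\newcommand{\g}{\mathfrak g}
\newcommand{\qf}{\mathsf q}
\newcommand{\pot}{\mathsf w}
\newcommand{\WW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\newcommand{\att}{\mathrm{att}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Att}{Att}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
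\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Stable envelopes on all quiver varieties]{A closed Hall algebra formula for\\ stable envelopes on all quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a closed formula for the elliptic stable envelopes of an arbitrary Nakajima quiver variety, for every torus, chamber and generic stability condition. The fixed points need not be isolated. The formula is a Hall algebra product of explicit kernels, and it comes from a class on the permutohedral toric variety. We deduce that the elliptic cohomology of a quiver variety is, for generic parameters, the space of theta functions satisfying the wheel conditions. We also obtain a closed formula for off-shell Bethe vectors, and a theta function identity for every quiver and every pair of dimension vectors.
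\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The elliptic stable envelopes of Aganagic and Okounkov \cite{AO1,O1} are canonical correspondences between a symplectic variety $X$ and the components $F$ of the fixed locus of a torus. When $X$ is a Nakajima quiver variety they produce elliptic $R$-matrices, they govern the monodromy of curve counting difference equations, and they degenerate to the K-theoretic and cohomological envelopes \cite{MO}. They are defined by a uniqueness property. In this paper we compute them for every quiver.

Closed formulas are known for cotangent bundles of flag varieties \cite{RTV}, for Hilbert schemes \cite{S}, for cyclic quivers \cite{D}, and for bow varieties of type A \cite{BR2}. In the last of these works, which is our starting point, Botta and Rim\'anyi write each stable envelope as a Hall algebra product of very simple atoms. All these formulas rest on the fact that the fixed points are isolated and have a combinatorial description.

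For a general quiver the Hall algebra structure survives \cite{B1,B2,BD,COZZ}, but the atoms do not. The factors of the product are the nonabelian stable envelopes of quiver varieties with one-dimensional framing. Outside type A these varieties are usually not points, and their cohomology is as complicated as the Kac polynomials of the quiver. Their envelopes exist by an inductive argument \cite{O2}, and abelianization \cite[\S4.3]{AO1} relates them to hypertoric varieties once suitable lifts of classes are chosen. To our knowledge no closed formula valid for all quivers was known, even in ordinary cohomology.

We avoid choosing a basis of the cohomology and write down the whole correspondence at once. Let $t_1,\dots,t_n$ and $s_1,\dots,s_n$ be the Chern roots on two copies of a quiver variety, and put $x_c=t_c-s_c$ and $x_0=0$. Our atom is, up to a constant, the symmetrization of
\begin{equation}\label{eq:intro}
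\sum_{\pi}\ \zeta^+_\pi(t)\,\zeta^-_\pi(s)\prod_{k=1}^n\delta\bigl(x_{\pi_k}-x_{\pi_{k-1}},\,z_{\pi,k}\bigr),
\qquad \delta(u,z)=\frac{\vt(u+z)}{\vt(u)\vt(z)}.
\end{equation}
Here $\pi$ runs over the orderings of $\{0,1,\dots,n\}$, the $\zeta_\pi^\pm$ are the usual factors of the Hall product, and the $z_{\pi,k}$ are shifted partial sums of K\"ahler parameters. Call this function $K$. For a torus acting on the framing, our main result, Theorem~\ref{thm:main}, reads
\[
\iota_*\Stab(F)=K_{v^1,w^1}\star K_{v^2,w^2}\star\dots\star K_{v^r,w^r},
\qquad F=\prod_j X(v^j,w^j).
\]
The map $\iota_*$ forgets the moment map equations, and it is injective. The theorem covers all other tori as well. Its right-hand side does not depend on the stability condition.

The proof is a direct construction. We close up the graph of the action of the maximal torus of the gauge group over the permutohedral variety, whose fixed points are the orderings $\pi$. We then weight the boundary divisors by K\"ahler parameters and push forward. Weighting boundary divisors is the method of Borisov and Libgober \cite{BL}, which Rim\'anyi and Weber applied to Schubert varieties \cite{RW}. Kernels obtained by partially compactifying a group action appear in \cite{BDF}, and our passage from the torus to the gauge group is a version of Martin's argument \cite{Ma}.

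The formula has three consequences.
\begin{itemize}
\item Weight functions satisfy wheel conditions \cite{BR2}. We prove the converse for all quivers: at generic parameters, the theta functions satisfying the wheel conditions \emph{are} the elliptic cohomology of $X$ (Theorem~\ref{thm:wheel}). The proof combines our kernel with a theorem of Negu\c t \cite{Ne} and a vanishing argument of Okounkov \cite{O2}.
\item The Bethe vectors of the Gaudin model are given, uniformly in the Lie algebra, by a sum over words \cite{SV,FV}. For quantum groups there are general constructions \cite{EKP,AO2}, while closed formulas have been found case by case, as in \cite{TV}. Corollary~\ref{cor:bethe} is a sum over words valid for every quiver.
\item The kernel $K$ has rank $\dim H^*(X)$. This gives a theta function identity for every quiver and every pair of dimension vectors (Corollary~\ref{cor:identities}). Fay's trisecant identity is the case of one vertex and $v=w=1$.
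\end{itemize}
We do not prove new cases of 3d mirror symmetry. Where the formula of \cite{BR2} applies, it is shorter than ours.

Sections \ref{sec:quiver}--\ref{sec:stab} fix the notation. The results are stated in \S\ref{sec:formula} and proved in \S\ref{sec:proof} and \S\ref{sec:wheelproof}. The applications are in \S\ref{sec:app}.

\section{Quiver varieties}\label{sec:quiver}

\subsection{Definition}
Fix a finite quiver with vertex set $I$. Loops and multiple arrows are allowed. Let $V_i$ and $W_i$ be vector spaces of dimensions $v_i$ and $w_i$, and put
\[
G=\prod_i\GL(V_i),\qquad N=\bigoplus_{e:i\to j}\Hom(V_i,V_j)\oplus\bigoplus_i\Hom(W_i,V_i).
\]
Let $H\subset G$ be the diagonal torus, $\mathfrak h\subset\g$ the Lie algebras, and $S$ the Weyl group. We call the $n=\sum v_i$ basis vectors of the $V_i$ \emph{letters}. A letter $c$ has a color in $I$ and defines a character $t_c$ of $H$. Characters are written additively.

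Let $T$ be the torus with one character $m_e$ for each arrow, one character $a_k$ for each basis vector of the $W_i$, and one more character $\h$. It acts on $N$ so that the weights are $t_d-t_c+m_e$ and $t_c-a_k$. For a representation $U$ we write $\h U$ for $U$ with all weights shifted by $\h$. Put
\[
M=N\oplus\h N^\vee,\qquad P=N-\g ,
\]
and let $\mu:M\to\h\g$ be the moment map.

A character $\eta\in\Z^I$ of $G$ is \emph{generic} if $\eta\cdot d\ne0$ for all dimension vectors $0\ne d\le v$. Every chamber of stability conditions contains such a character. A point of $M$ is semistable if some polynomial $f$ with $f(gx)=\eta(g)^kf(x)$, $k>0$, does not vanish at it. For generic $\eta$ all semistable points are stable, $G$ acts freely on $M^\sst$, and $\mu$ is a submersion there. We obtain a closed embedding of smooth varieties \cite{Na}
\[
\iota:\ X=X(v,w)=\mu^{-1}(0)^\sst/G\ \hookrightarrow\ \wt X=M^\sst/G .
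\]
Both are projective over the affine quotient $M/\!\!/G$. The normal bundle is $\h\g$, and $TX=P+\h P^\vee$. Since $T$ contains the dilations of $M$, the fixed loci $X^T$ and $\wt X^T$ are projective. We will use the following property of a stable point $x$ and a nontrivial cocharacter $\lambda$ of $G$:
\begin{equation}\label{eq:HM}
\lim_{\epsilon\to0}\lambda(\epsilon)x\ \text{ exists}\quad\Longrightarrow\quad\langle\eta,\lambda\rangle>0 .
\end{equation}

\subsection{Torus fixed components}
Let $A\subset\ker\h$ be a subtorus. Given a homomorphism $\phi:A\to H$, let $a\in A$ act on representations of $G\times T$ as $(\phi(a),a)$. Let $G^\phi$ be the centralizer of $\phi$, with Weyl group $S^\phi$. The fixed locus $X^A$ is the disjoint union, over the $S$-orbits of such $\phi$, of the varieties
\[
F=(M^\phi\cap\mu^{-1}(0))^\sst/G^\phi\ \subset\ \wt F=(M^\phi)^\sst/G^\phi ,
\]
where $M^\phi$ is the fixed subspace. We call the nonempty ones fixed components. The embedding $X\times F\hookrightarrow\wt X\times\wt F$ is also denoted by $\iota$.

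Fix a chamber, and a generic cocharacter $\sigma$ of $A$ in it. Each of the representations $M,N,P,\g$ splits as
\[
U=U^\phi+U^\att+U^\rep
\]
according to whether the $\sigma$-weight is zero, positive or negative. Let $\Att(F)\subset X$ be the set of points whose limit under $\sigma(\epsilon)$, $\epsilon\to0$, lies in $F$. The \emph{height} of $F$ is $\hgt F=\langle\eta,\phi\sigma\rangle$. Let $X^{<F}$ be the union of the sets $\Att(F')$ with $\hgt F'<\hgt F$.

\begin{lemma}\label{lem:att}
Consider the stable points $x=x_0+x_+\in M^\phi\oplus M^\att$ with $\mu(x)=0$. If $x_0$ is unstable then $[x]\in X^{<F}$. The points with $x_0$ stable form a smooth variety, cut out transversally by $\mu:M^\phi\oplus M^\att\to\h(\g^\phi\oplus\g^\att)$. Its quotient by the parabolic subgroup with Lie algebra $\g^\phi\oplus\g^\att$ is $\Att(F)$.
\end{lemma}

\begin{proof}
The limit of $\sigma(\epsilon)[x]$ exists in $M/\!\!/G$, hence in $X$. Say it lies in $F'$. Choose a polynomial $f$ of $G$-weight $k\eta$ which is an $A$-eigenvector and does not vanish at the limit. Then $f(x)\ne0$, and the twisted action of $\sigma(\epsilon)$ multiplies $f(x)$ by $\epsilon^{k(\hgt F-\hgt F')}$. This product tends to $f(x_0)$, which is zero if $x_0$ is unstable. The first claim follows.

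If $x_0$ is stable then $d\mu_{x_0}$ is surjective in each $\sigma$-weight. This gives transversality at $x_0$, hence at $x$ by the $\sigma$-action. The quotient maps $\sigma$-equivariantly to $\Att(F)$. Both varieties contract onto $F$, and the map is an isomorphism on tangent spaces along $F$. So it is an isomorphism.
\end{proof}

The set $G(M^\phi\oplus M^\att)$ is closed, so the lemma also shows that $X^{<F}$ is closed.

\section{Elliptic cohomology classes}

\subsection{Theta functions and types}
Let $E=\C^\times/q^\Z$, with additive coordinate $u$, and
\[
\vt(u)=(e^{u/2}-e^{-u/2})\prod_{k>0}(1-q^ke^u)(1-q^ke^{-u}).
\]
For a torus $T'$ let $E_{T'}=\operatorname{Cochar}(T')\otimes E$. For a virtual representation $U$ with weights $\chi$ of multiplicities $n_\chi$ put
\[
\vt(U)=\prod\vt(\chi)^{n_\chi},\qquad \qf(U)=\sum n_\chi\chi^2 .
\]
The factor of automorphy of $\vt(U)$ depends only on the quadratic form $\qf(U)$. In this way every integral quadratic form $Q$ defines a line bundle on $E_{T'}$. We say that its sections have \emph{type} $Q$. For example, $\delta(u,z)$ has type $2uz$. The \emph{pairing} of $Q$ with a cocharacter $\lambda$ is the linear form $\frac12\partial_\lambda Q$.

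We add K\"ahler variables $z=(z_i)\in E^I$ and write $\langle z,t\rangle=\sum_c z_{\operatorname{color}(c)}t_c$.

\subsection{Classes}
A class of type $Q$ on a variety $Y$ is a section of the pullback of this line bundle to $\Ell(Y)\times E^I$, along the map given by Chern roots. Poles are allowed along divisors in the variables $z$ and $T/A$. We use the standard properties of equivariant elliptic cohomology \cite{GKV,Ga}, \cite[\S2]{AO1}. These are homotopy invariance, descent along free actions, classes with support, the Thom isomorphism, proper pushforward, and localization. In particular:
\begin{itemize}
\item A section of a vector bundle $\mathcal U$ refines $\vt(\mathcal U)$ to a class supported on its zero locus. If the section is transversal, this is the fundamental class of that locus.
\item Pushforward along a proper map $Y\to Y'$ takes type $Q+\qf(TY-TY')$ to type $Q$.
\item Pushforward along a full flag bundle with relative tangent bundle $U$ takes a function $f$ of the Chern roots to $\Sym(f/\vt(U))$. Here $\Sym$ is the sum over the Weyl group.
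\end{itemize}

Let $\FF$ be the field of rational functions on $E_T\times E^I$. Over $\FF$, the classes of a given type on a $T$-variety $Y$ form a vector space $\Ell(Y)_\FF\cong H^*(Y^T)\otimes\FF$. Since $\Ell_T(X\times F)$ is flat over $E_T$, a class on $X\times F$ is determined by its image over $\FF$.

\begin{lemma}\label{lem:inj}
Over $\FF$, the map $\iota^*$ is surjective and $\iota_*$ is injective, both for $X$ and for $X\times F$. Moreover $\dim\Ell(X)_\FF=\dim H^*(X)$.
\end{lemma}

\begin{proof}
Tautological classes generate $H^*(X)$ \cite{MN}. Hence $X$ has no odd cohomology, $\dim H^*(X^T)=\dim H^*(X)$, and tautological classes generate $H_T^*(X)$. By localization, $H^*(\wt X^T)\to H^*(X^T)$ is surjective. Both varieties are smooth and projective, so the pushforward is injective by Poincar\'e duality. The elliptic pushforward differs from it by invertible factors. Finally, $F^T$ and $\wt F^T$ are unions of components of $X^T$ and $\wt X^T$.
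\end{proof}

\section{Stable envelopes}\label{sec:stab}

Write $t$ for the Chern roots on $X$ and $s$ for those on $F$. The elliptic stable envelope $\Stab(F)$ for the polarization $P$ is a class on $X\times F$ of type
\begin{equation}\label{eq:type}
\qf(P)(t)-\qf(P)(s)+2\langle z,t-s\rangle+\qf(TF+TX^\rep)(s),
\end{equation}
see \cite{AO1,O1}. We normalize it as in \cite[\S4]{BR2}. The diagonal and support axioms imply
\begin{equation}\label{eq:axiom}
\Stab(F)\big|_{(X\setminus X^{<F})\times F}=[\Att(F)],
\end{equation}
where $\Att(F)$ is embedded as the graph of the limit map. We recall why this property suffices.

\begin{lemma}[\cite{AO1}]\label{lem:unique}
At most one class of type \eqref{eq:type} satisfies \eqref{eq:axiom}.
\end{lemma}

\begin{proof}
Take the difference of two such classes, and add back the sets $\Att(F')\subset X^{<F}$ in order of decreasing height. Suppose the difference vanishes before $\Att(F')$ is added. Afterwards it is the pushforward of a class on $\Att(F')\times F$, that is, on $F'\times F$. This class is unique because $\vt(TX^\rep)$ is not a zero divisor on $F'$.

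The cocharacter $\sigma$ acts trivially on $F'\times F$, so it defines an action of $E$ on $\Ell_T(F'\times F)$. The type of our class pairs with it to $\langle z,\phi'\sigma-\phi\sigma\rangle$ plus a multiple of $\h$. The first term is nonzero because the heights differ. So for generic $z$ the line bundle is nontrivial of degree zero on each orbit, and the class vanishes.
\end{proof}

\section{Shuffle formula for stable envelopes of quiver varieties}\label{sec:formula}

\subsection{The kernel \texorpdfstring{$K$}{K}}
Add a symbol $0$ to the set of letters. It stands for the framing, and $t_0=s_0=0$. Let $\pi=(\pi_0,\dots,\pi_n)$ be an ordering of these $n+1$ symbols. Every weight of $M$ or $\g$ restricts to $H$ as some $t_d-t_c$. We call it positive if $c$ precedes $d$, negative if $d$ precedes $c$, and neutral if $c=d$. Thus
\[
M=M_++M_-+M_0,\qquad \g=\g_++\g_-+\mathfrak h .
\]
The part $M_0$ consists of the diagonal entries of loops and does not depend on $\pi$. Put
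\[
\zeta^+_\pi=\vt(M_++\h\g_--\g_+),\qquad \zeta^-_\pi=\vt(M_-+\h\g_+-\g_-).
\]
For $1\le k\le n$ let $1_k$ be the indicator function of $\{\pi_k,\dots,\pi_n\}$. Define a cocharacter $\lambda_k$ of $H$ and a linear form $u_k$ by
\[
\langle t_c,\lambda_k\rangle=1_k(c)-1_k(0),\qquad u_k=(t-s)_{\pi_k}-(t-s)_{\pi_{k-1}} .
\]
Then $t-s=\sum_k u_k\lambda_k$. For any cocharacter $\lambda$ of $H$ put
\begin{equation}\label{eq:zlambda}
z_\lambda=\langle z,\lambda\rangle+\h\sum_{\chi\in P}\min\bigl(0,\langle\chi,\lambda\rangle\bigr),
\end{equation}
where the weights of $\g$ in $P=N-\g$ are counted with a minus sign.

\begin{definition}\label{def:K}
The kernel of the quiver for the dimension vectors $v,w$ is
\[
K_{v,w}(t,s;z)=\frac{\vt(M_0)\,\vt(\h)^n}{|S|}\ \Sym_t\Sym_s\sum_\pi\zeta^+_\pi(t)\,\zeta^-_\pi(s)\prod_{k=1}^n\delta(u_k,z_{\lambda_k}).
\]
\end{definition}

The terms have poles in $t$ and $s$. We will see in \S\ref{sec:class} that the sum does not.

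\begin{example}\label{ex:K}
For one vertex, no arrows, $v=1$ and $w=r$, there are two orderings:
\begin{multline*}
\frac{K_{1,r}}{\vt(\h)}=\delta(t-s,z)\prod_k\vt(t-a_k)\vt(\h+a_k-s)\\
-\delta(t-s,z+r\h)\prod_k\vt(\h+a_k-t)\vt(s-a_k).
\end{multline*}
For $r=1$, Fay's identity turns this into a product:
\begin{equation}\label{eq:fay}
K_{1,1}=\vt(\h)^2\,\frac{\vt(t-a+z)}{\vt(z)}\cdot\frac{\vt(\h+a-s+z)}{\vt(z+\h)} .
\end{equation}
The factor depending on $t$ is, up to conventions, a one-tie function of \cite{BR2}.
\end{example}

\subsection{The \texorpdfstring{$W$}{W} function}
Let $F$ be the fixed component attached to $\phi$. Define $K^\phi$ by Definition~\ref{def:K} and \eqref{eq:zlambda}, with $M^\phi,\g^\phi,P^\phi,S^\phi$ in place of $M,\g,P,S$. Let $\kappa$ be the $H$-weight of $\det P^\att$.

\begin{definition}\label{def:W}
With $S$ acting on the $t$ variables, put
\[
W_F(t,s)=\sum_{g\in S/S^\phi}g\left[\frac{\vt(M^\rep+\h\g^\att)}{\vt(\g^\rep)}(t)\ K^\phi(t,s;z+\h\kappa)\right].
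\]
\end{definition}

Suppose that $A$ acts only on the framing and splits it as $w=w^1+\dots+w^r$. Then $F=\prod_jX(v^j,w^j)$. In this case we write
\[
K_{v^1,w^1}\star\dots\star K_{v^r,w^r}
\]
for the expression of Definition~\ref{def:W} with $K^\phi$ replaced by $\prod_jK_{v^j,w^j}$. Up to conventions, this is the product in the framed elliptic Hall algebra of \cite{B1,BR2}, taken in the $t$ variables. The term $\h\kappa$ is its dynamical shift.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every quiver, all $v,w$, every generic $\eta$, every torus $A\subset\ker\h$, every chamber and every fixed component $F$,
\[
\iota_*\Stab(F)=W_F(t,s)\qquad\text{on }\wt X\times\wt F .
\]
If $A$ acts only on the framing, then also $\iota_*\Stab(F)=K_{v^1,w^1}\star\dots\star K_{v^r,w^r}$.
\end{theorem}

By Lemma~\ref{lem:inj} this determines $\Stab(F)$. On tautological classes $\iota_*$ is multiplication by $\vt(\h\g)(t)\,\vt(\h\g^\phi)(s)$, so the theorem gives a precise meaning to the division by this factor. For $A=\{1\}$ it says that
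\begin{equation}\label{eq:diag}
K_{v,w}\big|_{\wt X\times\wt X}=\iota_*[\Delta_X].
\end{equation}

\begin{example}
Let $X=T^*\mathbb P^{r-1}$, with $\eta>0$ and the chamber $a_1<\dots<a_r$. At the $k$-th fixed point we have $s=a_k$ and $\kappa=k-1$, and $\iota_*$ is multiplication by $\vt(\h)^2$. From \eqref{eq:fay} we recover the known formula
\[
\Stab(F)=\prod_{j<k}\vt(\h+a_j-t)\cdot\frac{\vt(t-a_k+z+(k-1)\h)}{\vt(z+(k-1)\h)}\cdot\prod_{j>k}\vt(t-a_j).
\]
\end{example}

\subsection{K-theory and cohomology}
Set $z=-\varsigma\log q$ for a generic slope $\varsigma\in\mathbb R^I$ and let $q\to0$. Then $\Stab(F)$ tends to the normalized K-theoretic stable envelope, whose term of lowest degree is the cohomological one \cite[\S4.5]{AO1}, \cite[\S4]{BR2}. Taking these limits term by term gives the following.

\begin{corollary}\label{cor:KH}
Theorem~\ref{thm:main} holds in K-theory after the substitutions
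\[
\vt(u)\mapsto e^{u/2}-e^{-u/2},\qquad
\delta(u,z_\lambda)\mapsto\frac{e^{(\lfloor\langle\varsigma,\lambda\rangle\rfloor+1/2)u}}{e^{u/2}-e^{-u/2}} .
\]
It holds in cohomology after the substitutions $\vt(u)\mapsto u$ and $\delta(u,z_\lambda)\mapsto1/u$.
\end{corollary}

\subsection{Wheel conditions}
A \emph{wheel} is a pair of weights $\chi,\chi'$ of $M$ such that the product of the corresponding coordinates occurs in an off-diagonal entry of $\mu$. Then $\chi+\chi'=\h+t_{c'}-t_c$ for two letters $c\ne c'$ of the same color $i$. The \emph{wheel conditions} require a function to vanish on all loci $\chi=\chi'=0$. Explicitly, these loci are given by $t_{c'}=t_c-\h$ together with one of
\[
t_d=t_c-m_e\ \ (e:i\to j),\qquad t_d=t_{c'}+m_e\ \ (e:j\to i),\qquad t_{c'}=a_k,
\]
where $d$ has color $j$ and $a_k$ is a weight of $W_i$.

Let $\WW(v,w)$ be the $\FF$-vector space of $S$-invariant theta functions of $t$, without poles, of type $\qf(N)+2\langle z,t\rangle$, that satisfy the wheel conditions. The stability condition plays no role in this definition.

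\begin{theorem}\label{thm:wheel}
Let $\eta$ be generic. Every $f\in\WW(v,w)$ restricts on $\wt X$ to $\iota_*\alpha$ for a unique class $\alpha$, and $f\mapsto\alpha$ is an isomorphism
\[
\WW(v,w)\ \xrightarrow{\ \sim\ }\ \Ell(X)_\FF .
\]
In particular $\dim\WW(v,w)=\dim H^*(X)$. The inverse map is
\begin{equation}\label{eq:Psi}
\Psi(\alpha)(t)=\int_{\wt X}K_{v,w}(t,s;z)\,\wt\alpha(s),
\end{equation}
where $\wt\alpha$ is any extension of $\alpha$ to $\wt X$ and the integral is defined by localization.
\end{theorem}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Fans}
We prove both statements of Theorem~\ref{thm:main} together. Let $\Sigma$ be the fan of a smooth projective toric compactification $Z$ of $H$. Assume that no weight of $M^\phi$ or $\g^\phi$ changes sign on a cone of $\Sigma$, and that $\langle z,\lambda\rangle$ is a nonzero linear form for the generator $\lambda$ of each ray.

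The cones spanned by $\lambda_1,\dots,\lambda_n$, for all orderings $\pi$, form such a fan. Its toric variety is the permutohedral variety. If $A$ acts only on the framing, another such fan is the product of the permutohedral fans of the factors $X(v^j,w^j)$.

A maximal cone $c$ splits $M^\phi$, $\g^\phi$ and $P^\phi$ into positive, negative and neutral parts. It also defines coordinates $u_\lambda$ by $t-s=\sum_{\lambda\in c}u_\lambda\lambda$. In this section we include the dynamical shift in $z_\lambda$:
\[
z_\lambda=\langle z+\h\kappa,\lambda\rangle+\h\sum_{\chi\in P^\phi}\min\bigl(0,\langle\chi,\lambda\rangle\bigr).
\]
Put
\begin{align*}
\wt W_c={}&\vt(M^\rep+M^\phi_++\h\g^\att+\h\g^\phi_-)(t)\\
&\cdot\vt(M^\phi_-+M^\phi_0+\h\g^\phi_++\h\mathfrak h)(s)\prod_{\lambda\in c}\delta(u_\lambda,z_\lambda),\\
\Delta={}&\vt(\g^\rep+\g^\phi_+)(t)\,\vt(\g^\phi_-)(s).
\end{align*}
The function $\Delta$ does not depend on $c$, because reversing a root changes two signs. For the two fans above, the two right-hand sides in Theorem~\ref{thm:main} are equal to
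\begin{equation}\label{eq:WSigma}
\frac1{|S^\phi|}\Sym_t^{S}\Sym_s^{S^\phi}\Bigl(\frac1\Delta\sum_c\wt W_c\Bigr).
\end{equation}

\begin{lemma}\label{lem:type}
The type of $\wt W_c/\Delta$ does not depend on $c$. It is the sum of \eqref{eq:type} and $\qf(\h\g)(t)+\qf(\h\g^\phi)(s)$.
\end{lemma}

\begin{proof}
Let $Q=\qf(P+\h\g)+2\langle z,t\rangle=\qf(N)+\h^2\dim\g+2\langle z,t\rangle$, and put
\begin{align*}
U_c&=M^\rep+\h\g^\att-\g^\rep+M_+^\phi+\h\g^\phi_--\g_+^\phi,\\
U&=M^\rep+\h\g^\att-\g^\rep+M^\phi+\h\g^\phi-\g^\phi .
\end{align*}
A weight $\chi$ of $N^\att+N^\phi_-$ contributes $(\h-\chi)^2$ to $\qf(U_c)$, and a weight $\chi$ of $N^\rep+N^\phi_+$ contributes $\chi^2$. A root $\beta$ of $\g^\att+\g^\phi_-$ contributes $(\h+\beta)^2-\beta^2$. Hence
\begin{equation}\label{eq:linear}
Q-\qf(U_c)=2\langle z_c,t\rangle+(\text{terms independent of }t),
\end{equation}
where $z_c$ is $z$ plus $\h$ times the $H$-weight of $\det(P^\att+P^\phi_-)$. For a ray $\lambda$ of $c$ we have $\langle z_c,\lambda\rangle=z_\lambda$. So the $\delta$ factors together have type $2\langle z_c,t-s\rangle$, and the type of $\wt W_c/\Delta$ is
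\[
\qf(U_c)(t)+\qf(U-U_c)(s)+2\langle z_c,t-s\rangle=Q(t)-Q(s)+\qf(U)(s).
\]
It remains to note that $U-\h\g=TF+TX^\rep+\h\g^\phi$.
\end{proof}

\subsection{A class on the closure of the graph}\label{sec:class}
Let $H\times H\times T$ act on $M\times M^\phi$, with characters $t$ on the first factor and $s$ on the second. Let it act on $Z\supset H$ by $h\mapsto h_1hh_2^{-1}$. The tangent weights at the fixed point $c$ are the $u_\lambda$.

By the assumption on $\Sigma$, each $H$-weight of $M^\phi$ extends to a morphism $Z\to\mathbb P^1$. Therefore the graph $\{(h,x_0,y):x_0=hy\}$ closes up to a vector subbundle
\[
\mathcal V(M^\phi)\subset Z\times M^\phi\times M^\phi .
\]
Its fiber at $c$ is given by $x_0=0$ in the positive weights, $y=0$ in the negative weights, and $x_0=y$ in the neutral weights. In the same way we define $\mathcal V(\h\g^\phi)$. The map $\mu\times\mu$ takes $\mathcal V(M^\phi)$ to $\mathcal V(\h\g^\phi)$. Indeed, this holds over $H$ by equivariance, and hence everywhere.

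Consider the smooth variety $\mathcal T=\mathcal V(M^\phi)\times M^\att$ and the proper map
\[
p:\mathcal T\to M\times M^\phi,\qquad (h,x_0,y,x_+)\mapsto(x,y),\quad x=x_0+x_+ .
\]
On $\mathcal T$, the bundle $\mathcal U=\mathcal V(\h\g^\phi)\oplus\h\g^\att$ has the section $(\mu(x_0),\mu(y),\mu(x)^\att)$. The element $\mu(x)$ has no repelling part, and its fixed part is $\mu(x_0)$. So the zero locus $\mathcal Z$ of the section is given by $\mu(x)=\mu(y)=0$.

Let $D_\lambda$ be the Chern root of the boundary divisor of $Z$ attached to $\lambda$. It restricts to $u_\lambda$ at a fixed point $c\ni\lambda$ and to $0$ at the other fixed points. Define a class on $\mathcal T$ with support in $\mathcal Z$:
\[
\beta=\vt(\mathcal U)\prod_\lambda\frac{\vt(D_\lambda+z_\lambda)}{\vt(z_\lambda)} .
\]

\begin{lemma}\label{lem:push}
The pushforward $p_*\beta$ is defined, as a class with support in $p(\mathcal Z)$. Without its support, it is the function $\sum_c\wt W_c$.
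\end{lemma}

\begin{proof}
Let $\nu$ be the normal bundle of $\mathcal T$ in $Z\times M\times M^\phi$. We must show that the line bundle of $\beta\,\vt(\nu)/\vt(TZ)$ on $\Ell(Z)$ is pulled back from the elliptic cohomology of a point. At the fixed point $c$,
\begin{align*}
\nu&=(M^\rep+M^\phi_+)(t)+(M^\phi_-+M_0^\phi)(s),\\
\mathcal U&=(\h\g^\att+\h\g^\phi_-)(t)+(\h\g^\phi_++\h\mathfrak h)(s).
\end{align*}
So $\beta\,\vt(\nu)/\vt(TZ)$ restricts at $c$ to $\wt W_c$.

By the Stanley--Reisner presentation, the coordinates $D_\lambda$ and $s$ identify $\Ell_{H\times H\times T}(Z)$ with the reduced union of the coordinate subvarieties
\[
E_c=\{D_\lambda=0\text{ for }\lambda\notin c\}\subset E^{\{\text{rays}\}}\times E_{H\times T}.
\]
Here $t=s+\sum D_\lambda\lambda$. In K-theory, $\mathcal U$, $\nu$ and $TZ$ are sums of line bundles. Hence our line bundle is given by a quadratic form in these coordinates. By Lemma~\ref{lem:type}, on every $E_c$ this form agrees with one fixed form in $t,s,z$ and the characters of $T$. Equal forms have equal factors of automorphy, so the two line bundles are identified on each $E_c$. These identifications agree on the intersections $E_c\cap E_{c'}$, which are again coordinate abelian subvarieties. Sections on a union of coordinate subvarieties are compatible tuples of sections, so the identifications glue.

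The last claim is the localization formula on $Z$.
\end{proof}

In particular $\sum_c\wt W_c$ has no poles in $t$ and $s$. Neither has \eqref{eq:WSigma}, because antisymmetric functions are divisible by $\Delta$.

\subsection{Descent to the quiver variety}
Put
\[
Y=\mu^{-1}(0)^\sst/H,\qquad Y_F=(M^\phi\cap\mu^{-1}(0))^\sst/H .
\]
Restrict $p_*\beta$ to the stable locus of both factors. There $\{\mu(x)=\mu(y)=0\}$ is a submanifold containing the support. By the Thom isomorphism, $p_*\beta$ is the pushforward of a class $\gamma$ on $Y\times Y_F$.

Fix one maximal cone to define $\g^\phi_\pm$. Let $B\subset G$ and $B'\subset G^\phi$ be the Borel subgroups with Lie algebras $\mathfrak h+\g^\phi_-+\g^\att$ and $\mathfrak h+\g^\phi_+$. Dividing by $B$ and $B'$ instead of $H$ gives flag bundles
\[
\rho:\mathcal F\to X,\qquad \rho':\mathcal F'\to F .
\]
Their relative tangent bundles are $\g^\rep+\g^\phi_+$ and $\g^\phi_-$. The maps $Y\to\mathcal F$ and $Y_F\to\mathcal F'$ are bundles of affine spaces, so we may regard $\gamma$ as a class on $\mathcal F\times\mathcal F'$. Put
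\[
\mathcal S=\frac1{|S^\phi|}(\rho\times\rho')_*\gamma .
\]
By Lemma~\ref{lem:type}, this class is defined and has type \eqref{eq:type}. The flag bundles extend to $\wt X\times\wt F$. So Lemma~\ref{lem:push} shows that $\iota_*\mathcal S$ is the function \eqref{eq:WSigma}. By Lemma~\ref{lem:unique}, the next proposition completes the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:norm}
On $(X\setminus X^{<F})\times F$ we have $\mathcal S=[\Att(F)]$.
\end{proposition}

\begin{proof}
We work over this open set throughout.

\emph{The boundary of $Z$ does not contribute.} Let $(h,x_0,y,x_+)\in\mathcal Z$ lie over the open set. Then $y$ is stable, and so is $x_0$ by Lemma~\ref{lem:att}. Suppose that $h$ lies on the divisor attached to $\lambda$. Then $y$ has no component of negative $\lambda$-weight, and $x_0$ has no component of positive $\lambda$-weight. By \eqref{eq:HM}, both $\langle\eta,\lambda\rangle$ and $\langle\eta,-\lambda\rangle$ are positive, which is impossible. Hence $h\in H$.

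Over $H$ all $D_\lambda$ vanish, so $\beta=\vt(\mathcal U)$. By Lemma~\ref{lem:att} the section of $\mathcal U$ is transversal. Since $H$ acts freely on stable points, $p$ is an embedding on $\mathcal Z$. Therefore $\gamma$ is the fundamental class of
\[
\Gamma=\{(x,y):x\in M^\phi\oplus M^\att,\ x_0\in Hy\}/(H\times H)\ \subset\ Y\times Y_F .
\]

\emph{Pushforward along $\rho$.} Let $B^\phi=B\cap G^\phi$ and
\[
\Gamma_B=\{(x,y):x\in M^\phi\oplus M^\att,\ x_0\in B^\phi y\}/(B\times H)\ \subset\ \mathcal F\times Y_F .
\]
On the preimage of $\Gamma_B$ in $Y\times Y_F$ we can write uniquely $x_0=\exp(\xi)hy$, with $\xi\in\g^\phi_-$ and $h\in H$. The element $h$ identifies the Chern roots $t$ and $s$. The section $\xi$ cuts out $\Gamma$ transversally. Hence
\[
\gamma=\vt(\g^\phi_-)(s)\,[\Gamma_B].
\]
Using $B^\phi$ to arrange $x_0=y$, we see from Lemma~\ref{lem:att} that $\rho\times1$ maps $\Gamma_B$ isomorphically onto $\Att(F)\times_FY_F$. So $(\rho\times1)_*\gamma$ is the product of $\vt(\g^\phi_-)(s)$ and the pullback of $[\Att(F)]$.

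\emph{Pushforward along $\rho'$.} The relative tangent bundle of $\rho'$ is $\g^\phi_-$. Thus $\rho'_*\vt(\g^\phi_-)=\Sym(1)=|S^\phi|$, and the proposition follows.
\end{proof}

\subsection{Symmetric quivers}
The construction also applies without a moment map, in the setting of \cite{IMZ,COZZ}. Let $M$ be the representation space of a framed quiver, let $T$ scale its arrows and framing vectors, and suppose that $M$ is self-dual over $G\times A$. Put $X=M^\sst/G$. Choose an $S$-invariant integral quadratic form $Q_0$ for $H\times T$ that restricts to $\frac12\qf(M-\g)$ on $H\times A$. Define $\Stab(F)$ by \eqref{eq:type} and \eqref{eq:axiom}, with $Q_0$ in place of $\qf(P)$.

Delete all terms $\h\g$, including $\h\mathfrak h$, and take $Q=Q_0+2\langle z,t\rangle$. Then $U_c$ contains one member of each pair of opposite nonzero $H\times A$-weights of $M-\g$. So $Q_0-\qf(U_c)$ vanishes on $H\times A$. Hence \eqref{eq:linear} holds, and it defines $z_c$. Put $z_\lambda=\langle z_c,\lambda\rangle$. This does not depend on the cone $c\ni\lambda$, because a weight that changes sign between two such cones vanishes on $\lambda$.

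\begin{proposition}
In this setting $\Stab(F)$ is the function \eqref{eq:WSigma}. It lifts to a class with support in a closed subset of $X\times F$ that is proper over $X$, and on which $\pot(x)=\pot(y)$ for every $G\times A$-invariant potential $\pot$.
\end{proposition}

\begin{proof}
We have just checked \eqref{eq:linear}. In Lemma~\ref{lem:unique}, self-duality replaces the multiple of $\h$ by a character of $T/A$. The symplectic structure is used nowhere else, so the proof above applies with $\mu=0$. On $\mathcal T$, the points $x_0$ and $y$ have the same image in $M/\!\!/G$, by continuity from $H$. So $\mathcal S$ is supported where the $\sigma$-limit of $x$ in $M/\!\!/G$ is the image of $y$. This closed set has both properties.
\end{proof}

\section{Proof of the wheel theorem}\label{sec:wheelproof}

Throughout this section we work over $\FF$, and $\WW=\WW(v,w)$.

\subsection{Wheel conditions and supports}
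A homomorphism $\tau:T\to H$ defines an $\FF$-point $t=\tau$ of $E_H/S$. For a representation $U$ let $U^\tau$ be the span of the weights vanishing at this point. The fixed locus $\wt X^T$ is the union of the varieties $\wt X^\tau=(M^\tau)^\sst/G^\tau$, and we put $X^\tau=X\cap\wt X^\tau$. In the coordinates $t-\tau$, the completed local ring at $\tau$ is the completion of $H^*_{G^\tau}(\mathrm{pt})\otimes\FF$. A function is restricted to $\wt X^\tau$ through its germ at $\tau$.

\begin{lemma}\label{lem:local}
The germ at $\tau$ of any $f\in\WW$ lifts to the completion of
\[
H^*_{G^\tau}\bigl(M^\tau,M^\tau\setminus\mu^{-1}(0)\bigr)\otimes\FF .
\]
\end{lemma}

\begin{proof}
We use the main theorem of \cite{Ne}. For any quiver, and for independent parameters $e^\h$ and $e^{m_e}$, it says that the shuffle algebra defined by the wheel conditions is generated in degree one. In other words, a symmetric Laurent polynomial in the $e^{t_c}$ satisfies the wheel conditions if and only if it has the form $\sum_\pi\Sym(g_\pi\zeta^+_\pi)$. Here the $g_\pi$ are Laurent polynomials and $\vt(u)$ is replaced by $1-e^{-u}$. The framed case follows by treating each framing vector as a new vertex of dimension one.

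Complete this equality of ideals at $\tau$. Each factor of $\zeta^+_\pi$ becomes a unit, or a unit times a linear form in $t-\tau$. The wheel loci through $\tau$ become linear subspaces. We obtain an equality of ideals defined over $\Q$: the invariant power series vanishing on these subspaces are the sums of the series
\[
\Sym\bigl(g\cdot e(M^\tau_++(\h\g)^\tau_-)/e(\g^\tau_+)\bigr).
\]
Here $e$ is the ordinary Euler class and $\Sym$ runs over the Weyl group of $G^\tau$. The elliptic wheel loci through $\tau$ are the same subspaces, so the germ of $f$ is such a sum.

Now $\mu$ maps $M^\tau_-$ to $(\h\g)^\tau_-$, and $M^\tau_0=0$. Let $B_-\subset G^\tau$ be the negative Borel subgroup. The displayed series is the pushforward, along $G^\tau\times_{B_-}M^\tau_-\to M^\tau$, of $g$ times the Euler class refined by $\mu$. So it lifts to a class with support in $\mu^{-1}(0)$.
\end{proof}

\subsection{The tripled quiver}
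Put $M'=M\oplus(\h\g)^\vee$ and $X'=(M')^\sst/G$. The function $\pot(x,\xi)=\langle\xi,\mu(x)\rangle$ on $X'$ is $T$-invariant.

\begin{lemma}\label{lem:triple}
Every $f\in\WW$ restricts on $\wt X$ to $\iota_*\alpha$ for a unique $\alpha$. If $\alpha=0$, then $f$ restricts to zero on $X'$.
\end{lemma}

\begin{proof}
Fix $\tau$, and let $b$ be a lift given by Lemma~\ref{lem:local}. Its restriction to the stable locus lies in $H^*(\wt X^\tau,\wt X^\tau\setminus X^\tau)\cong H^*(X^\tau)$. This proves the existence of $\alpha$, and Lemma~\ref{lem:inj} gives uniqueness. If $\alpha=0$ then this restriction of $b$ is zero.

The projection from $\{\Real\pot>0\}$ to $\{\mu\ne0\}$ is a bundle of half-spaces. Let $O\subset X'^\tau$ be the open set where $x$ is stable. Then the restriction map above factors as
\begin{multline*}
H^*_{G^\tau}(M'^\tau,\Real\pot>0)\to H^*(X'^\tau,\Real\pot>0)\\
\to H^*(O,\Real\pot>0)=H^*(\wt X^\tau,\wt X^\tau\setminus X^\tau).
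\end{multline*}
It suffices to show that the second arrow is an isomorphism. Then $b$ vanishes on $X'^\tau$, and so does $f$.

Both groups are the cohomology of the complex $\mathcal K=R\Gamma_{\Real\pot\le0}\Q$. Its restriction to $\pot^{-1}(0)$ is the complex of vanishing cycles \cite[\S8.6]{KS}, which is supported on the critical locus. The complex $\mathcal K$ is conic for the dilations of $\xi$. These contract $O$ into $\pot^{-1}(0)$. They also contract the affine quotient, over which $X'^\tau$ is proper, into $\pot^{-1}(0)$. So on both spaces the cohomology of $\mathcal K$ equals that of the vanishing cycles.

At a critical point we have $\xi\cdot x=0$. Thus $\xi$ lies in the Lie algebra of the stabilizer of the stable point $(x,\xi)$, and $\xi=0$. Hence the critical locus lies in $O$, and the arrow is an isomorphism.
\end{proof}

The next lemma is an instance of the argument of \cite{O2}.

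\begin{lemma}\label{lem:window}
An $S$-invariant theta function of type $\qf(N)+2\langle z,t\rangle$ that restricts to zero on $X'$ is zero.
\end{lemma}

\begin{proof}
Consider the Kempf--Ness stratification of the unstable locus of $M'$ \cite{Ki}. Each stratum has a primitive cocharacter $\lambda$ with $\langle\eta,\lambda\rangle\ne0$, with centralizer $L$, and a center $C\subset(M')^\lambda$. By the Thom isomorphism, the elliptic cohomology with support in the stratum is $\Ell_{L\times T}(C)$, twisted by the form $-\qf(\nu)$, where
\[
\nu=(M')^{\lambda<0}-\g^{\lambda<0}=N^{\lambda<0}+\h(N^{\lambda>0})^\vee+(\h\g^{\lambda>0})^\vee-\g^{\lambda<0}.
\]
By the long exact sequences of the stratification, it suffices to show that the sheaf $\Ell_{L\times T}(C)$, twisted by $\qf(N)+2\langle z,t\rangle-\qf(\nu)$, has no cohomology.

This sheaf is a direct summand of the pushforward of the analogous sheaf for $H\times T$. Since $\lambda$ acts trivially on $C$, the sheaf $\Ell_{H\times T}(C)$ is pulled back along $E_{H\times T}\to E_{H/\lambda\times T}$. The twisting form pairs with $\lambda$ to $\langle z,\lambda\rangle$ plus a multiple of $\h$. The first term is nonzero because $\langle\eta,\lambda\rangle\ne0$. So on each fiber the twist is a nontrivial line bundle of degree zero, and all direct images vanish.
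\end{proof}

\subsection{End of the proof}
Lemmas \ref{lem:triple} and \ref{lem:window} show that $f\mapsto\alpha$ is defined and injective.

Each $\zeta^+_\pi$ vanishes on each wheel locus. Indeed, either $\chi$ or $\chi'$ is a weight of $M_+$, or both are negative and $\chi+\chi'$ is a weight of $\h\g_-$. For generic $s$, the denominators in Definition~\ref{def:K} do not vanish identically on the locus. Together with Lemmas \ref{lem:type} and \ref{lem:push}, this shows that
\begin{equation}\label{eq:tensor}
K_{v,w}(t,s)=\sum_j f_j(t)\,g_j(s),\qquad f_j\in\WW,
\end{equation}
for some theta functions $g_j$. So \eqref{eq:Psi} defines an element of $\WW$. By \eqref{eq:diag} it restricts on $\wt X$ to $\iota_*\alpha$. This proves surjectivity and the formula for the inverse. Theorem~\ref{thm:wheel} follows.\qed

\section{Application: Bethe vectors and \texorpdfstring{$\vt$}{theta} function identities}\label{sec:app}

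\subsection{Bethe vectors}
A class supported on $\mu^{-1}(0)$ satisfies the wheel conditions, as one sees by restricting it to a point whose only nonzero coordinates are those of a wheel \cite{Ne,Gu}. By Theorem~\ref{thm:wheel}, the map $\Psi$ is therefore the nonabelian stable envelope of \cite{O2}. It is the elliptic version of the off-shell Bethe vector of \cite{AO2}.

Take $\eta=(1,\dots,1)$, so that a point is stable when the image of the framing generates it. Let $\mathbf i=(i_1,\dots,i_n)$ be a word containing each color $i$ exactly $v_i$ times. Number the letters so that the $k$-th has color $i_k$, and use the ordering $(0,1,\dots,n)$. Let $B_+$ be the Borel subgroup with Lie algebra $\mathfrak h+\g_+$. The moment map is a section of $\h\g_+$ on the smooth projective variety $M_+^\sst/B_+$. Its zero locus $\mathcal H_{\mathbf i}$ thus has a virtual class. It parametrizes points of $X$ with a composition series of type $\mathbf i$, that is, chains of Nakajima's Hecke correspondences.

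\begin{corollary}\label{cor:bethe}
For every quiver and every $\alpha\in\Ell(X)_\FF$,
\[
\Psi(\alpha)=\vt(\h)^n\sum_{\mathbf i}\Sym_t\Bigl[\zeta^+_{\mathbf i}(t)\int_{[\mathcal H_{\mathbf i}]^{\mathrm{vir}}}\alpha\prod_{k=1}^n\delta\bigl(t_k-t_{k-1}-s_k+s_{k-1},\,z_{\lambda_k}\bigr)\Bigr].
\]
\end{corollary}

\begin{proof}
Insert Definition~\ref{def:K} in \eqref{eq:Psi}. For generic $t$ the $\delta$ factors are regular on $\wt X$, so we may integrate term by term. The group $S$ permutes the orderings freely, so we may drop $1/|S|$ and keep one ordering in each orbit. The class $\Sym_s(g\,\vt(M_0)\zeta^-_\pi)$ is the pushforward of $g\,\vt(\h\g_+)$ from $M_+^\sst/B_+$. If a letter precedes $0$, then no point of $M_+$ is generated by the framing, and this variety is empty. The remaining orbits are the words $\mathbf i$.
\end{proof}

The integrals are matrix coefficients of products of Drinfeld currents. For comparison, the Gaudin weight function of \cite{SV}, for a highest weight vector $\mathbf v$ placed at $a$, is
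\[
\sum_{\mathbf i}\Sym_t\frac{f_{i_n}\cdots f_{i_1}\mathbf v}{(t_1-a)(t_2-t_1)\cdots(t_n-t_{n-1})}.
\]
Corollary~\ref{cor:bethe} has the same shape. The generators $f_i$ are replaced by currents, each $t_k$ is measured from the position $s_k$ of its current, and the Hall factor $\zeta^+_{\mathbf i}$ is inserted.

\subsection{Change of stability}
Let $X_\eta$ and $X_{\eta'}$ be the quiver varieties for two generic stability conditions. Theorem~\ref{thm:wheel} identifies both of their cohomologies with $\WW(v,w)$. Isomorphisms of this kind enter the monodromy of vertex functions \cite{O2}. Formula \eqref{eq:Psi} computes them.

\begin{corollary}
The resulting isomorphism $\Phi:\Ell(X_\eta)_\FF\to\Ell(X_{\eta'})_\FF$ is given by
\[
\iota_*\Phi(\alpha)=\int_{\wt X_\eta}K_{v,w}\big|_{\wt X_{\eta'}\times\wt X_\eta}\ \wt\alpha .
\]
\end{corollary}

\subsection{Identities}

\begin{corollary}\label{cor:identities}
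Let $r=\dim H^*(X(v,w))$. The kernel $K_{v,w}(t,s)$ has rank $r$ over $\FF$. In particular, for arbitrary points $t^{(0)},\dots,t^{(r)}$ and $s^{(0)},\dots,s^{(r)}$,
\[
\det\bigl(K_{v,w}(t^{(j)},s^{(k)};z)\bigr)_{j,k=0}^{r}=0 .
\]
The symmetrization of \eqref{eq:intro} vanishes identically if and only if $X(v,w)$ is empty.
\end{corollary}

\begin{proof}
The rank is at most $r$ by \eqref{eq:tensor} and Theorem~\ref{thm:wheel}. It is at least $r$ by \eqref{eq:diag}, because the diagonal has rank $r$ and $\iota_*$ is injective.
\end{proof}

For a quiver without loops, $X(v,w)$ is nonempty exactly when $\sum w_i\Lambda_i-\sum v_i\alpha_i$ is a weight of the irreducible Kac--Moody module of highest weight $\sum w_i\Lambda_i$ \cite{Na}. So every element below the highest weight that is not a weight gives a vanishing sum of products of theta functions. When $X(v,w)$ is a point, the sum splits as a function of $t$ times a function of $s$. The smallest such splitting is Fay's identity \eqref{eq:fay}. For the quiver $E_8$ and the zero weight of the adjoint representation, $X$ is the minimal resolution of the $E_8$ surface singularity. There a sum over the orderings of $30$ symbols collapses to a kernel of rank $9$.

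\end{document}
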